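\documentclass[runningheads]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\LinDP}{\textsc{Lin}DP}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\newcommand{\problembox}[1]{\begin{center}\fbox{\begin{minipage}{11.5cm}%
\smallskip #1\smallskip\end{minipage}}\end{center}}

\begin{document}

\title{A quasi-polynomial time algorithm for linearizing determinantal
problems and for Edmonds' problem of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Linearization and Edmonds' problem of bounded rank}
\institute{}
\maketitle

\begin{abstract}
A polynomial objective is linearizable if it agrees with a linear one on all
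feasible solutions. We study this property for problems whose feasible
solutions are the monomials of the determinant or Pfaffian of a rational
symbolic matrix $A_0+\sum_e y_eA_e$ with $\rank A_e\le k$. Paths in acyclic
digraphs, perfect matchings in arbitrary graphs, and intersection and parity
problems for rational matroids all have $k\le 2$. For objectives of fixed
degree and polylogarithmic $k$ we solve the linearization problem
deterministically in quasi-polynomial time. The same method computes the rank
of any such matrix of size $N$ in deterministic time $N^{\bigO(k^2\log^6N)}$.
Edmonds' problem is thus derandomized, in quasi-polynomial time, for every
bounded rank of the coefficient matrices. Both results follow from a local
characterization of the underlying polynomial identities.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is about recognizing nonlinear combinatorial optimization problems
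that are linear problems in disguise. Let $E=\{1,\dots,n\}$ be a ground set and
let $\cF\subseteq\N^E$ be a finite set of feasible solutions. An
\emph{order-$d$ cost function} is a polynomial $q\in\Q[x_1,\dots,x_n]$ of degree
at most $d$, and the associated problem is
\begin{equation}\label{eq:problem}
 \min\{\,q(x) : x\in\cF\,\}.
\end{equation}
For 0/1 vectors this amounts to charging a cost for every set of at most $d$
chosen elements. The case $d=2$ already contains the quadratic assignment,
spanning tree and shortest path problems, all of which are NP-hard. Their linear
versions are easy, which motivates the following notion, due to
Bookhold~\cite{Bookhold} in the case of assignments.

\begin{definition}
The cost function $q$ is \emph{linearizable} on $\cF$ if there is a vector
$c\in\Q^E$ such that $q(x)=\sum_{e\in E}c_ex_e$ for all $x\in\cF$.
\end{definition}

The \emph{linearization problem} asks for such a vector $c$, or for the answer
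that none exists. So far it has mostly been treated one problem at a time.
Kabadi and Punnen~\cite{KP} solved it for the quadratic assignment problem on
complete bipartite graphs. \'Custi\'c and Punnen~\cite{CP} characterized the
linearizable quadratic spanning tree instances on several classes of graphs, and
de Meijer and Sotirov~\cite{MS} gave sufficient conditions for cycle covers.
Waddell~\cite{Waddell} expressed linearizability in general through the affine
hull of a lifted solution set. For $s$-$t$-paths the problem is coNP-complete in
digraphs with cycles~\cite{WG}. In acyclic digraphs Hu and Sotirov~\cite{HS}
solved the quadratic case in polynomial time, and they showed how linearizable
instances yield lower bounds for~\eqref{eq:problem}. \c{C}ela, Klinz, Lendl,
Woeginger and Wulf~\cite{Source} then proved that linearizability in acyclic
digraphs is a local property and obtained a linear time algorithm for every
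fixed order. Their result raises the question of how far locality extends beyond
paths.
\smallskip

Paths in acyclic digraphs, assignments, trees and cycle covers have one feature
in common. They are the monomials of the determinant of a matrix
\begin{equation}\label{eq:pencil}
 A(y)=A_0+\sum_{e\in E}y_eA_e
\end{equation}
whose coefficient matrices $A_e$ have small rank. Matchings in nonbipartite
graphs arise in the same way from a Pfaffian. For such \emph{determinantal
problems} linearizability is a polynomial identity. It can therefore be tested
by random evaluation, in the manner of Lov\'asz~\cite{Lov79}, and the difficulty
is to find a deterministic test.

This difficulty is present before any costs are considered. Deciding whether a
feasible solution exists means deciding whether~\eqref{eq:pencil} is
nonsingular, and computing the rank of~\eqref{eq:pencil} is \emph{Edmonds'
problem}~\cite{Edmonds}, one of the central questions of derandomization~\cite{KI}.
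Deterministic polynomial time algorithms are known when the $A_e$ have rank
one~\cite{Geelen99,IKS,Lov89}, for skew-symmetric matrices of rank
two~\cite{Lov89}, and when the rank equals the noncommutative
rank~\cite{GGOW,IQS}. The rank can also be approximated arbitrarily
well~\cite{BJP}. Identity tests in related models include a polynomial one for
sums of two rank-one determinants~\cite{CGGR}, a polynomial one for multilinear
bounded-read formulas~\cite{AMV}, and a subexponential one for bounded-read
oblivious branching programs~\cite{AFSSV}. Lower bounds for the permanent give
general identity tests~\cite{KI}, and Goel~\cite{Goel} recently obtained a
subexponential algorithm for exact matching along this route. We know of no
earlier deterministic quasi-polynomial algorithm for Edmonds' problem with
arbitrary coefficient matrices of rank two.
\medskip

\textbf{Contribution and organization of the paper.}
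Let $\rank A_e\le k$ for all $e\in E$, and let $N$ bound $n$ and the dimensions
of the matrices. We show that the identities in question have a local
characterization. We attach to every point $y$ a family of explicit matrices,
and we call $y$ stable if none of their ranks can be raised by changing a few
coordinates of $y$. An identity that holds at one stable point holds everywhere
(Theorem~\ref{thm:local}). Stable points can be found by local search, and this
leads to the following deterministic algorithms.
\begin{itemize}
\item Edmonds' problem is solvable in time $N^{\bigO(k^2\log^6N)}$
(Theorem~\ref{thm:edmonds}). This is quasi-polynomial for every constant, and
even polylogarithmic, $k$. As consequences we obtain quasi-polynomial tests for
sums of polylogarithmically many such determinants, for bounded-read formulas
and branching programs with no multilinearity assumption, and for generic
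rigidity of bounded-degree graphs in every dimension (Corollary~\ref{cor:apps}).
\item For every fixed order $d$ the linearization problem of every determinantal
problem is solvable in time $N^{\bigO(k^{2d}\log^{4d+2}N)}$
(Theorem~\ref{thm:lin}). A basis of the subspace of all linearizable cost
functions can be computed in the same time (Theorem~\ref{thm:subspace}).
\end{itemize}
We do not obtain polynomial running times, and the proofs need characteristic
zero. For paths in acyclic digraphs the algorithm of~\cite{Source} remains much
faster.

Several ingredients have precedents. Local search on the evaluations of a
symbolic matrix goes back to Geelen~\cite{Geelen99,Geelen00}. That restrictions
to few variables depend on few parameters is the basis of Nechiporuk-type lower
bounds~\cite{HJ,Kalorkoti}. Shifts, Jacobians and derivatives with distinct
leading monomials are established tools in identity
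testing~\cite{ASSS,ASS,FS,SV}, and logarithmically many doubling rounds occur
in~\cite{FGT}. The new step is Lemma~\ref{lem:halving}. It combines derivatives
of a relation that fails only at high order so that their first-order parts
cancel. What remains is quadratic in other relations, and one of those must fail
at half the order.
\smallskip

Section~\ref{defi:sec} fixes the notation. Section~\ref{charact:sec} proves the
local characterization, and Section~\ref{algo:sec} derives the algorithms. The
subspace of linearizable instances is the subject of Section~\ref{sec:subspace}.

\section{Notations and preliminaries}\label{defi:sec}

A \emph{pencil} is a matrix of the form~\eqref{eq:pencil} with rational
$A_0,\dots,A_n$. It is \emph{$k$-bounded} if $\rank A_e\le k$ for all $e\in E$.
There is no condition on $A_0$. A \emph{generating polynomial} of a square
pencil is $F=\det A$, or $F=\Pf A$ if all coefficient matrices are
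skew-symmetric. We write $F=\sum_xF_xy^x$ and take
\[
 \cF=\{x\in\N^E : F_x\ne0\}
\]
as the set of feasible solutions of the \emph{determinantal problem} (DP)
defined by~$F$. The following examples are classical~\cite{Lov89}.
\begin{itemize}
\item Let $Y$ be the adjacency matrix of an acyclic digraph in which arc $e$ has
weight $y_e$. Deleting row $t$ and column $s$ from $\Id-Y$ gives a $1$-bounded
pencil whose feasible solutions are the $s$-$t$-paths.
\item Let $(b_e)$ and $(c_e)$ be families of rational vectors spanning the same
space $\Q^p$. By the Cauchy--Binet formula, the feasible solutions of
$\det\sum_ey_eb_ec_e^{\top}$ are the common bases of the two matroids. Here
$k=1$. Special cases are assignments in arbitrary bipartite graphs, spanning
trees, arborescences and directed cycle covers.
\item The feasible solutions of $\Pf\sum_ey_e(b_ec_e^{\top}-c_eb_e^{\top})$ are
the parity bases of the pairs $\{b_e,c_e\}$. Here $k=2$. Perfect matchings in
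arbitrary graphs are a special case.
\end{itemize}

\problembox{\textbf{Problem:} The linearization problem for determinantal
problems of order $d$ (\LinDP$_d$)\\[1ex]
\textbf{Instance:} A $k$-bounded pencil with generating polynomial $F$, and an
order-$d$ cost function $q$.\\[1ex]
\textbf{Question:} Find $c\in\Q^E$ with $q(x)=\sum_ec_ex_e$ for all $x\in\cF$,
or report that there is none.}

Let $\theta_e=y_e\,\partial/\partial y_e$. For a cost function $q$ we put
\begin{equation}\label{eq:gq}
 g_q:=q(\theta_1,\dots,\theta_n)F=\sum_{x\in\cF}q(x)F_x\,y^x .
\end{equation}
Thus $q$ vanishes on $\cF$ if and only if $g_q$ is the zero polynomial.

Throughout, $d\ge1$ is fixed, and $N\ge2$ is an upper bound on $n$, on $k$ and
on the dimensions of the matrices. Running times refer to the bit model and omit
a factor polynomial in the encoding length of the input. Logarithms have base~2.

We compare exponent vectors by the graded lexicographic order $\prec$. It is a
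well-order, it refines the total degree, and it is compatible with addition.
Subsets of $E$ are identified with 0/1 vectors, and
$\partial_X=\prod_{e\in X}\partial/\partial z_e$. The \emph{order} of a vector of
formal power series is the least degree of a monomial occurring in it, or
$\infty$ if there is none. A series in $z=(z_e)_{e\in E}$ \emph{vanishes on}
$W\subseteq E$ if it becomes zero when all $z_e$ with $e\notin W$ are set to
zero.

\section{A local characterization of vanishing polynomials}\label{charact:sec}

This section proves Theorem~\ref{thm:local}. The theorem does not refer to
determinants. It applies to every polynomial whose behaviour in few variables is
described by few numbers, in the following sense.

\begin{definition}\label{def:model}
Let $g,f\in\Q[y]$ with $f\neq0$, and call $y\in\Q^E$ \emph{regular} if
$f(y)\ne0$. A \emph{local model} of $g$ consists of a rational map
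$\Phi_I\colon\Q^E\dashrightarrow\Q^{D_I}$, the \emph{state of $I$}, for each
$I\subseteq E$. Its denominators are powers of $f$, and the following hold.
\begin{enumerate}
\item[(i)] The polynomial $g$ is a linear combination of the coordinates of
$\Phi_\emptyset$.
\item[(ii)] For all $I,Z\subseteq E$ we are given a vector $\Psi_{I,Z}(s,u)$ of
power series in $u=(u_e)_{e\in Z}$, with coefficients that are polynomials in
$s\in\Q^{D_{I\cup Z}}$, such that
\begin{equation}\label{eq:update}
 \Phi_I(y+u)=\Psi_{I,Z}\bigl(\Phi_{I\cup Z}(y),u\bigr)
 \qquad\text{for all regular }y .
\end{equation}
\end{enumerate}
\end{definition}

In~\eqref{eq:update} the vector $u$ is extended by zeros, and the left side
stands for its Taylor series at $u=0$. Fix a local model of a polynomial $g$ of
degree at most $N$. Let $\tau=\lfloor\log N\rfloor+1$, and suppose that $\ell$
and $D$ are positive integers with
\begin{equation}\label{eq:param}
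 D_I\le D<2^\ell\qquad\text{whenever } |I|\le L:=\ell\tau .
\end{equation}
We put $r:=2D+\ell+1$.

For $Z\subseteq E$ with $|Z|=\ell$, list the subsets of $Z$ as
$X_1\prec X_2\prec\dots\prec X_{2^\ell}$. Each initial segment of this list is
closed under taking subsets. Hence the monomials in $u$ other than
$u^{X_1},\dots,u^{X_i}$ span an ideal. Let $\cT_i$ be the quotient of $\Q[[u]]$
by this ideal. It is an algebra with basis $u^{X_1},\dots,u^{X_i}$.

\begin{definition}\label{def:stable}
The \emph{test matrices} at a regular point $y$ are the following.
\begin{enumerate}
\item[(a)] The $1\times1$ matrix $(g(y))$.
\item[(b)] The Jacobian matrix of $\Phi_I$ at $y$, for each $I$ with $|I|\le L$.
\item[(c)] The matrix $M_{I,Z,i}(y)$, for $|I|\le L-\ell$, $|Z|=\ell$ and
$1\le i\le2^\ell$. Its columns are the following elements of
$\cT_i^{D_I}\cong\Q^{iD_I}$:
\begin{align}
 &\frac{\partial\Psi_{I,Z}}{\partial s_j}\bigl(\Phi_{I\cup Z}(y),u\bigr)
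   &&(1\le j\le D_{I\cup Z}),\label{eq:col1}\\
 &u^{X_j}\,\frac{\partial\Phi_I}{\partial y_e}(y+u)
   &&(1\le j\le i,\ e\in E).\label{eq:col2}
\end{align}
\end{enumerate}
A regular point $y^*$ is \emph{stable} if no test matrix has a larger rank at a
regular point that differs from $y^*$ in at most $r$ coordinates.
\end{definition}

\begin{theorem}\label{thm:local}
Let $y^*$ be a stable point. Then $g$ is the zero polynomial if and only if
$g(y^*)=0$.
\end{theorem}

The matrices of type (c) cannot be omitted. Take $g=y_1\cdots y_n$ with $n$
large and $\Phi_I=((y_e)_{e\in I},\prod_{e\notin I}y_e)$. Changing $r$
coordinates of the origin raises no rank of type (a) or (b). On the other hand,
making the coordinates in $Z$ nonzero raises the rank of $M_{\emptyset,Z,1}$.
\smallskip

The proof requires two lemmas. Fix a stable point $y^*$ and expand
$\varphi_I(z):=\Phi_I(y^*+z)$ as a power series in $z$. Regular points are dense
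in every affine subspace through $y^*$. Stability therefore implies the
following.
\begin{quote}
$(*)$ Let $|W|\le r$ and $z_e=0$ for $e\notin W$. Then the rank of each test
matrix at $y^*+z$, taken over the field $\Q(z_e:e\in W)$, equals its rank
at~$y^*$.
\end{quote}

Let $|I|\le L$, and let $\rho_I$ be the rank of the Jacobian of $\Phi_I$ at
$y^*$. Choose a nonsingular $\rho_I\times\rho_I$ submatrix, with column set
$B_I\subseteq E$. Note that $|B_I|\le D$. Write $s-\Phi_I(y^*)=(a,b)$ for
$s\in\Q^{D_I}$, where $a$ consists of the $\rho_I$ coordinates belonging to the
chosen rows. For $z$ supported on $B_I$, the map $z\mapsto a(\varphi_I(z))$ is
an invertible formal change of variables. So there is a unique vector $h_I$ of
power series with $b(\varphi_I(z))=h_I(a(\varphi_I(z)))$ for such $z$. Define
\[
 P_I(s):=b-h_I(a),\qquad \nu_I(z):=P_I(\varphi_I(z)),
\]
where in $\nu_I$ all $n$ variables are free. The equations $P_I=0$ describe the
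states that can be reached by changing only the coordinates in $B_I$, and the
\emph{deviation} $\nu_I$ measures how they fail in general. Let $\sigma(I)$ be
the order of $\nu_I$. Since $\nu_I(0)=0$, we have $\sigma(I)\ge1$.

We call $(a,p)$ with $p=P_I(s)$ the \emph{adapted coordinates} for $I$. They are
formal coordinates at $\Phi_I(y^*)$. The locus $p=0$ is parametrized by
$\varphi_I(z)$ with $z$ supported on $B_I$.

\begin{lemma}\label{lem:small}
If $|I|\le L$ and $|W|\le D+\ell+1$, then $\nu_I$ vanishes on $W$.
\end{lemma}

\begin{proof}
Let $z$ be supported on $W'=W\cup B_I$. This set has at most $r$ elements. Let
$z'$ consist of the variables in $W'\setminus B_I$. Then
$(a(\varphi_I(z)),z')$ is a system of formal coordinates on $\Q^{W'}$. In these
coordinates $\varphi_I-\Phi_I(y^*)$ has the form $(a,h(a,z'))$, and its Jacobian
has rank $\rho_I+\rank(\partial h/\partial z')$. By $(*)$ this rank is at most
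$\rho_I$, so $\partial h/\partial z'=0$. As the characteristic is zero,
$h(a,z')=h(a,0)=h_I(a)$.\qed
\end{proof}

\begin{lemma}\label{lem:halving}
If $|I|\le L-\ell$ and $\sigma(I)<\infty$, then there is a set $Z$ with
$|Z|=\ell$ and $\sigma(I\cup Z)\le\sigma(I)/2$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the $\prec$-smallest exponent occurring in any component of
$\nu_I$, say in the first component $\nu_{I,1}$. Its degree is $\sigma(I)$. By
Lemma~\ref{lem:small} the support of $\alpha$ has more than $\ell$ elements. Let
$Z$ consist of $\ell$ of them, and put $J=I\cup Z$.

The expression $P_I(\Psi_{I,Z}(s,u))$ is a vector of power series in
$s-\Phi_J(y^*)$ and~$u$. For $X\subseteq Z$ let $Q_X(s)$ be the coefficient of
$u^X$ in it. By~\eqref{eq:update} we have
$P_I(\Psi_{I,Z}(\varphi_J(z),u))=\nu_I(z+u)$, and hence
\begin{equation}\label{eq:QX}
 Q_X(\varphi_J(z))=\partial_X\nu_I(z).
\end{equation}
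Let $(a,p)$ be the adapted coordinates for $J$. By Lemma~\ref{lem:small},
$\nu_I$ vanishes on $B_J\cup Z$. So~\eqref{eq:QX} shows that $Q_X$ vanishes on
the locus $p=0$. We may therefore write
\begin{equation}\label{eq:linear}
 Q_X\equiv\Lambda_X(a)\,p\pmod{(p)^2},
\end{equation}
where $(p)$ is the ideal generated by the components of $p$, and $\Lambda_X$ is
a matrix over $\cS:=\Q[[a]]$. Let $\Lambda^{(i)}$ be the matrix obtained by
stacking $\Lambda_{X_1},\dots,\Lambda_{X_i}$.
\smallskip

\noindent\textbf{Claim:} For each $i$, the rank of $\Lambda^{(i)}$ over the
fraction field of $\cS$ equals the rank of $\Lambda^{(i)}(0)$.
\smallskip

To prove the claim, let $z$ be supported on $B_J$ and put $y=y^*+z$. The change
of variables $a=a(\varphi_J(z))$ identifies $\cS$ with $\Q[[z_e:e\in B_J]]$. The
ring $\cS_i:=\cS\otimes\cT_i$ is local, and it is free of rank $i$ over $\cS$.
The Jacobian of $P_I$, evaluated at $\Phi_I(y+u)$, defines an $\cS_i$-linear map
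\[
 G\colon\cS_i^{D_I}\to\cS_i^{D_I-\rho_I}.
\]
Since $P_I=b-h_I(a)$ in the coordinates chosen for $I$, the matrix of $G$ has
the form $(\ast\ \ \Id)$. So $G$ is split surjective, and its kernel projects
isomorphically onto the $\rho_I$ chosen coordinates.

By the chain rule, $G$ maps $(\partial\Phi_I/\partial y_e)(y+u)$ to
$(\partial\nu_I/\partial z_e)(z+u)$. This is zero, because $\nu_I$ vanishes on
$B_J\cup Z\cup\{e\}$ by Lemma~\ref{lem:small}. The vectors with $e\in B_I$ even
form an $\cS_i$-basis of $\ker G$, because their chosen coordinates form a
matrix that is invertible at $z=0$, $u=0$. Consequently the
columns~\eqref{eq:col2} span $\ker G$ over~$\cS$, and $\ker G$ is a direct
summand of rank $i\rho_I$ over $\cS$.

Again by the chain rule, $G$ maps the columns~\eqref{eq:col1} to the columns of
the Jacobian of $(Q_{X_1},\dots,Q_{X_i})$ with respect to $s$, evaluated at
$\varphi_J(z)$. This point lies on $p=0$. By~\eqref{eq:linear}, that Jacobian is
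therefore the product of $(0\ \ \Lambda^{(i)})$ and the invertible Jacobian of
the map $s\mapsto(a,p)$. It follows that
\[
 \rank M_{I,Z,i}(y)=i\rho_I+\rank\Lambda^{(i)},
\]
both over the fraction field of $\cS$ and at $z=0$. The two values of the left
side agree by $(*)$, since $|B_J|\le r$. This proves the claim.
\smallskip

Let $t_0=0$ and $t_i=\rank\Lambda^{(i)}(0)$. The sequence
$t_0,t_1,\dots,t_{2^\ell}$ is nondecreasing and bounded by $D<2^\ell$. Hence
$t_i=t_{i-1}$ for some $i\geq1$. Choose $t_{i-1}$ rows of $\Lambda^{(i-1)}$ that
are independent at $a=0$. They have a maximal minor which is a unit of~$\cS$. By
the claim they span the rows of $\Lambda^{(i)}$ over the fraction field, and by
Cramer's rule they then do so over $\cS$. Apply this to the first row of
$\Lambda_{X_i}$. In view of~\eqref{eq:linear} we obtain $c_{j,v}\in\cS$ with
\[
 Q_{X_i,1}-\sum_{j<i}\sum_v c_{j,v}(a)\,Q_{X_j,v}\ \in\ (p)^2 ,
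\]
where $v$ runs over the components. Now substitute $s=\varphi_J(z)$, this time
with all $n$ variables free. Then $p$ becomes $\nu_J(z)$, and each $c_{j,v}(a)$
becomes a power series $\hat c_{j,v}(z)$. By~\eqref{eq:QX}, the series
\begin{equation}\label{eq:combination}
 \partial_{X_i}\nu_{I,1}-\sum_{j<i}\sum_v\hat c_{j,v}\;\partial_{X_j}\nu_{I,v}
\end{equation}
has order at least $2\sigma(J)$.

Since $X_i$ is contained in the support of $\alpha$, the first term
of~\eqref{eq:combination} contains the monomial $z^{\alpha-X_i}$. Every exponent
in the double sum has the form $\beta-X_j+\delta$ with $\beta\succeq\alpha$,
$j<i$ and $\delta\in\N^E$. None of them equals $\alpha-X_i$, because
\[
 \alpha+X_j\ \prec\ \alpha+X_i\ \preceq\ \beta+X_i+\delta .
\]
So $z^{\alpha-X_i}$ occurs in~\eqref{eq:combination}, and
$2\sigma(J)\le\sigma(I)$.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:local}]
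Suppose that $g(y^*)=0$ and $g\ne0$. By $(*)$ for the matrix of type~(a),
$g(y^*+z)$ vanishes on $B_\emptyset$. Hence the linear form that expresses $g$
through $\Phi_\emptyset$ vanishes on the locus $P_\emptyset=0$, and so it lies
in the ideal generated by the components of $P_\emptyset$. The order of
$g(y^*+z)$ is therefore at least $\sigma(\emptyset)$, which gives
$\sigma(\emptyset)\le\deg g\le N$. Applying Lemma~\ref{lem:halving} $\tau$ times
yields a set $I$ with $|I|\le L$ and $\sigma(I)\le N/2^\tau<1$. This contradicts
$\sigma(I)\ge1$. The converse implication is trivial.\qed
\end{proof}

\section{A quasi-polynomial time algorithm for the
\textsc{Lin}DP$_d$}\label{algo:sec}

We first solve an auxiliary identity problem, in which a regular point is part
of the input. Section~\ref{sec:edmonds} uses it to solve Edmonds' problem, which
in turn supplies regular points. Section~\ref{sec:lin} combines the two results.

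\subsection{The Zero Cost Problem of Order-$d$ (ZCP$_d$)}\label{sec:zcp}

\problembox{\textbf{Problem:} ZERO COST of Order-$d$ (ZCP$_d$)\\[1ex]
\textbf{Instance:} $m\le N$ pencils, all $k$-bounded, with generating
polynomials $F_1,\dots,F_m$; order-$d$ cost functions $q_1,\dots,q_m$; a point
$y^0\in\Q^E$ at which no $F_j$ vanishes.\\[1ex]
\textbf{Question:} Let $g=\sum_jq_j(\theta)F_j$. Find a point $y$ with
$g(y)\ne0$, or report that $g=0$.}

By~\eqref{eq:gq}, the case $m=1$ asks whether all feasible solutions have cost
zero. It plays the role that the All Paths Equal Cost Problem has
in~\cite{Source}.

We construct a local model for one summand $g_q=q(\theta)F$, with $f=F$. Let
$\mathfrak n$ be the ideal of $\Q[\varepsilon_e:e\in E]$ generated by the
variables, and put $\cR=\Q[\varepsilon]/\mathfrak n^{d+1}$. Write
$q(x)=\sum_{|\beta|\le d}q_\beta\prod_e\binom{x_e}{\beta_e}$, and define a linear
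map $\lambda\colon\cR\to\Q$ by $\lambda(\varepsilon^\beta)=q_\beta$. Then
$\lambda(\prod_e(1+\varepsilon_e)^{x_e})=q(x)$ for all $x\in\N^E$. With
$\tilde y_e:=(1+\varepsilon_e)y_e$ we get
\begin{equation}\label{eq:lambda}
 g_q(y)=\lambda(F(\tilde y)).
\end{equation}

Factor $A_e=U_eV_e$, where $U_e$ has $k$ columns and $V_e$ has $k$ rows. If $y$
is regular, then $A(\tilde y)$ is invertible over $\cR$. For $I\subseteq E$
define the block matrix
\[
 K_I(y):=\bigl((1+\varepsilon_{e'})\,V_e\,A(\tilde y)^{-1}\,U_{e'}\bigr)_{e,e'\in I}
 =C_I(y)+H_I(y),
\]
where $C_I$ is the part that is free of $\varepsilon$, and $H_I$ has entries in
$\mathfrak n$. Let $H_I^\gamma$ range over the monomials of degree at most $d$ in
the $(k|I|)^2$ entries of $H_I$, including the monomial~$1$. We set
\[
 w_{I,\gamma}(y):=\lambda\bigl(F(\tilde y)\,H_I(y)^\gamma\bigr),\qquad
 \Phi_I:=\bigl(C_I,\ (w_{I,\gamma})_\gamma\bigr).
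\]

\begin{lemma}\label{lem:model}
The maps $\Phi_I$ form a local model of $g_q$ with $D_I\le2((k|I|)^2+1)^d$. The
coefficient of $u^\beta$ in $\Psi_{I,Z}$ has degree at most $|\beta|+d+1$.
\end{lemma}

\begin{proof}
The bound on $D_I$ follows by counting monomials, and $\Phi_\emptyset=g_q$
by~\eqref{eq:lambda}. The only denominators are powers of $\det A(y)$, which is
$F(y)$ or $F(y)^2$.

Let $J=I\cup Z$. Let $U$ have the column blocks $(1+\varepsilon_e)U_e$ and let
$V$ have the row blocks $V_e$, for $e\in J$. Thus $K_J=VA(\tilde y)^{-1}U$. Let
$Y$ be block diagonal, with blocks $u_e\Id_k$ for $e\in Z$ and zero blocks for
$e\in J\setminus Z$. Replacing $y$ by $y+u$ adds $UYV$ to $A(\tilde y)$. By the
Woodbury identity and the matrix determinant lemma over $\cR[[u]]$, this
replacement has the effect
\begin{equation}\label{eq:woodbury}
 K_J\ \mapsto\ K_J(\Id+YK_J)^{-1},\qquad
 F(\tilde y)\ \mapsto\ F(\tilde y)\,\det(\Id+YK_J)^{\kappa}.
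\end{equation}
Here $\kappa=1$ for a determinant and $\kappa=1/2$ for a Pfaffian. In the latter
case the formula holds because two power series with the same square and the
same invertible constant term are equal.

Let $C$ and $H$ be $k|J|\times k|J|$ matrices of indeterminates, and let
$S(C,u)$ be the submatrix of $C(\Id+YC)^{-1}$ with block rows and columns in
$I$. Setting $\varepsilon=0$ in~\eqref{eq:woodbury} gives
$C_I(y+u)=S(C_J(y),u)$. For each $\gamma$ expand
\begin{equation}\label{eq:expand}
 \det\bigl(\Id+Y(C+H)\bigr)^\kappa\,\bigl(S(C+H,u)-S(C,u)\bigr)^\gamma
 =\sum_\delta c_{\gamma,\delta}(C,u)\,H^\delta .
\end{equation}
The coefficient of $u^\beta$ on the left is a polynomial of degree at most
$|\beta|+d$ in $C$ and~$H$. Substitute $C=C_J(y)$ and $H=H_J(y)$, multiply by
$F(\tilde y)$, and apply $\lambda$. The terms with $|\delta|>d$ disappear, since
$\mathfrak n^{d+1}=0$ in $\cR$. By~\eqref{eq:woodbury} we obtain
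\[
 w_{I,\gamma}(y+u)=\sum_{|\delta|\le d}c_{\gamma,\delta}(C_J(y),u)\,w_{J,\delta}(y).
\]
This formula and the one for $C_I(y+u)$ define $\Psi_{I,Z}$.\qed
\end{proof}

\begin{theorem}\label{thm:zcp}
The ZCP$_d$ can be solved deterministically in time
$N^{\bigO(mk^{2d}\log^{4d+2}N)}$. Each coordinate of the returned point is a
coordinate of $y^0$ or an integer with $\bigO(\log^3N)$ bits.
\end{theorem}

\begin{proof}
Concatenating the states of the $m$ summands gives a local model of $g$ with
$f=F_1\cdots F_m$. Let $\ell$ be the least positive integer such that
$D:=2m((k\ell\tau)^2+1)^d$ is smaller than $2^\ell$. Then~\eqref{eq:param} holds,
and
\[
 \ell=\bigO(\log N),\qquad L=\bigO(\log^2N),\qquad r=\bigO(mk^{2d}\log^{4d}N).
\]
There are $N^{\bigO(L)}$ test matrices, each of size $N^{\bigO(1)}$.

We first show how to evaluate them. For each pencil the matrix
$R=A(y)^{-1}(A(\tilde y)-A(y))$ has entries in $\mathfrak n$, so the series in
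\[
 A(\tilde y)^{-1}=\sum_{j\ge0}(-R)^jA(y)^{-1},\qquad
 F(\tilde y)=F(y)\exp\bigl(\kappa\tr\ln(\Id+R)\bigr)
\]
terminate after $d$ steps. Since $\dim\cR=\binom{n+d}{d}$, a state can be
computed in polynomial time. The first formula also shows that each coordinate
of a state is a polynomial of degree $\bigO(N)$ divided by $\det A(y)^{2d}$.
Apply Lemma~\ref{lem:model} with $\{e\}$ in place of $Z$ for the Jacobians, with
$Z$ for the columns~\eqref{eq:col1}, and with $Z\cup\{e\}$ for the
columns~\eqref{eq:col2}. It shows that every entry of a test matrix is a
polynomial of degree $\bigO(\ell)$ in the coordinates of one state. These
polynomials can be written down in time $N^{\bigO(\ell)}$ by
expanding~\eqref{eq:expand}. In particular, the entries of the test matrices are
polynomials in $y$ of degree $N^{\bigO(1)}$, divided by a common power of $f$.

Let $\pi(y)$ be the sum of the ranks of all test matrices at $y$. Choose
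$\Gamma=N^{\bigO(L)}$ so large that it bounds the degree of $f$ times the product
of the numerators of one minor from each test matrix. The algorithm starts at
$y^0$. In each step it inspects all points obtained from the current point $y$
by overwriting at most $r$ coordinates with values from $\{0,\dots,\Gamma\}$. If
one of them is regular and has a larger value of $\pi$, the algorithm moves
there. Otherwise it stops.

We show that the final point $y$ is stable. If not, some test matrix has a
larger rank at a regular point $y'$ that agrees with $y$ outside a set $W$ with
$|W|\le r$. For this matrix take a minor of largest size that is nonzero at
$y'$. For every other test matrix take a minor of largest size that is nonzero
at $y$. The product of $f$ and the numerators of these minors is a nonzero
polynomial of degree at most $\Gamma$ on the affine space $y+\Q^W$. So it is
nonzero for some assignment of values from $\{0,\dots,\Gamma\}$ to the
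coordinates in $W$. The resulting point is regular, no rank is smaller there,
and one rank is larger. Hence the algorithm would not have stopped.

By Theorem~\ref{thm:local} we may return $y$ if $g(y)\ne0$ and report $g=0$
otherwise. There are $N^{\bigO(L)}$ steps, because $\pi$ increases in each of
them, and a step inspects $N^{\bigO(Lr)}$ points. This gives the stated running
time. Finally, $\log\Gamma=\bigO(\log^3N)$.\qed
\end{proof}

\subsection{Edmonds' problem of bounded rank}\label{sec:edmonds}

\begin{theorem}\label{thm:edmonds}
The rank over $\Q(y)$ of a $k$-bounded pencil, and an integer point at which it
is attained, can be computed deterministically in time $N^{\bigO(k^2\log^6N)}$.
\end{theorem}

\begin{proof}
Start at $y^0=0$. Let $t$ be the rank of $A(y^0)$, and choose a $t\times t$
subpencil $A'$ that is nonsingular at $y^0$. For $t=0$ we put $\det A'=1$.
Consider a subpencil $B$ obtained by adding one row and one column to $A'$, and
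add a new variable $y_{n+1}$ to its corner entry. The new pencil is $k$-bounded
and has the determinant
\[
 F=\det B+y_{n+1}\det A' .
\]
Since $\det B(y^0)=0$, the point $(y^0,1)$ is regular. For $q=1-x_{n+1}$ we have
$g_q=\det B$. So Theorem~\ref{thm:zcp} with $m=d=1$ either finds a point at which
$B$ is nonsingular or shows that $\det B=0$.

In the first case the rank at the new point exceeds $t$, and we repeat the
procedure from there. If the second case occurs for all $B$, then the Schur
complement of $A'$ in $A$ is zero over $\Q(y)$, and the rank is $t$. There are
$\bigO(N^3)$ calls in total, and all points are integral with $\bigO(\log^3N)$
bits per coordinate.\qed
\end{proof}

An \emph{algebraic branching program} is an acyclic digraph whose arcs are
labelled by variables or rational numbers. It computes the sum, over all
$s$-$t$-paths, of the product of the labels.

\begin{corollary}\label{cor:apps}
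The following can be decided deterministically.
\begin{enumerate}
\item[(i)] In time $N^{\bigO(mk^2\log^6N)}$: whether a rational linear
combination of $m\le N$ determinants of $k$-bounded pencils is zero.
\item[(ii)] In time $N^{\bigO(k^2\log^6N)}$: whether an arithmetic formula or an
algebraic branching program of size at most $N$, in which each variable occurs
at most $k$ times, computes the zero polynomial.
\item[(iii)] In time $N^{\bigO(k^2\log^6N)}$: whether a graph with $v>\delta$
vertices and maximum degree at most $k$ is generically rigid in
$\mathbb R^\delta$, where $N=v(\delta+k)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) By Theorem~\ref{thm:edmonds} we can discard the determinants that are zero
and find a nonvanishing point for each of the others. Interpolate a curve of
degree less than $m$ through these points. Along the curve, the product of the
determinants is a nonzero univariate polynomial of degree at most $m^2N$. This
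yields a common regular point. Now apply Theorem~\ref{thm:zcp} with $d=1$ and
constant cost functions.

(ii) Series and parallel composition turn a formula into a branching program
with the same occurrences of variables. The first example of
Section~\ref{defi:sec}, with the labels as weights, turns the program into a
$k$-bounded pencil whose determinant is the computed polynomial up to sign.

(iii) The graph is generically rigid if and only if its symbolic rigidity matrix
has rank $\delta v-\binom{\delta+1}{2}$, see~\cite{AR}. This matrix is linear in
the coordinates of the vertices and has one row per edge. A coordinate of a
vertex occurs only in the rows of the incident edges, so the matrix is a
$k$-bounded pencil.\qed
\end{proof}

\subsection{The \textsc{Lin}DP$_d$ algorithm}\label{sec:lin}

The next lemma replaces the exponentially many feasible solutions by
polynomially many points, which do not depend on the cost function.

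\begin{lemma}\label{lem:points}
Given a $k$-bounded pencil with generating polynomial $F$, one can compute in
time $N^{\bigO(k^{2d}\log^{4d+2}N)}$ integer points $y^1,\dots,y^t$ with
$t\le\binom{n+d}{d}$ and the following property. An order-$d$ cost function $q$
vanishes on $\cF$ if and only if $g_q(y^i)=0$ for $i=1,\dots,t$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:edmonds}. If the pencil is singular, then
$\cF=\emptyset$ and the empty list will do. Otherwise we obtain a regular point
$y^0$. Start with the empty list. The conditions $g_q(y^i)=0$ for the points
found so far are linear equations in $q$, and their coefficients can be read off
from $F(\tilde y^i)$ by~\eqref{eq:lambda}. Compute a basis of the solution space,
and run the algorithm of Theorem~\ref{thm:zcp} from $y^0$ on each basis element.
If some run returns a point, append it to the list and repeat. This lowers the
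dimension of the solution space, so it happens at most $\binom{n+d}{d}$ times.

At the end, every solution $q$ satisfies $g_q=0$ and hence vanishes on $\cF$.
The converse is clear from~\eqref{eq:gq}. The points have $\bigO(\log^3N)$ bits
per coordinate, so all equations and bases have polynomial encoding length.\qed
\end{proof}

\begin{theorem}\label{thm:lin}
The \LinDP$_d$ can be solved deterministically in time
$N^{\bigO(k^{2d}\log^{4d+2}N)}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:points} to $q-\sum_ec_ex_e$. It shows that $c$ linearizes
$q$ if and only if
\begin{equation}\label{eq:system}
 \sum_{e\in E}c_e\,(\theta_eF)(y^i)=g_q(y^i)\qquad(i=1,\dots,t).
\end{equation}
This is a linear system of polynomial size.\qed
\end{proof}

Since~\eqref{eq:system} describes all linearizing vectors, a requirement such as
$c\ge0$ can be handled by linear programming. Once the points $y^i$ are known
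for a given graph or matroid, each further cost function is treated in
polynomial time.

\section{The subspace of linearizable instances}\label{sec:subspace}

For a fixed set $\cF$, the linearizable cost functions of order $d$ form a
subspace $\mathcal L_d$ of the space of all order-$d$ cost functions. A basis of
$\mathcal L_d$ is what the linearization-based bounds of Hu and
Sotirov~\cite{HS} require. For paths in acyclic digraphs such a basis was
computed in~\cite{HS} for $d=2$ and in~\cite{Source} for every fixed $d$. The
following theorem covers all determinantal problems.

\begin{theorem}\label{thm:subspace}
Given a $k$-bounded pencil with generating polynomial $F$, a basis of
$\mathcal L_d$ can be computed deterministically in time
$N^{\bigO(k^{2d}\log^{4d+2}N)}$.
\end{theorem}

\begin{proof}
Compute the points of Lemma~\ref{lem:points}. Regard~\eqref{eq:system} as a
homogeneous linear system in the pair $(q,c)$. Then $\mathcal L_d$ is the
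projection of its solution space to the coordinates of $q$, and Gaussian
elimination yields a basis.\qed
\end{proof}

\end{document}
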